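\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}[theorem]{Convention}

\newcommand{\Z}{\mathbb Z}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tot}{Tot}

\title[Finiteness properties of full groups]{Homological finiteness properties of topological full groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

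\begin{document}

\begin{abstract}
Let a countable group $Q$ act minimally and topologically freely, with comparison, on a locally compact Cantor space. The homeomorphisms of a compact open set that are locally determined by $Q$ form a group $\Gamma$.

For every $n$, we give a necessary and sufficient condition for $\Gamma$, and for its simple commutator subgroup, to have type $FP_n$. For a subshift the condition is that $Q$ has type $FP_n$, that the subsets of $Q$ on which configurations disagree are uniformly coarsely $(n-2)$-acyclic, and that the homology of the group is finitely generated through degree $n$.

It follows that the full group of a free minimal Cantor action of $\Z^d$ never has type $FP_{d+1}$. In the other direction, we construct a simple full group of type $F_\infty$ that preserves a probability measure.
\end{abstract}

\subjclass[2020]{Primary 20F65, 20J05; Secondary 37B05, 20E32}
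\keywords{topological full groups, generalized Thompson groups, finiteness properties}

\maketitle
\setcounter{tocdepth}{2}\tableofcontents

\section{Introduction}

A group has \emph{type $FP_n$} if the trivial module $\Z$ has a projective resolution that is finitely generated in degrees at most $n$. Type $FP_1$ is finite generation. For $n\geq2$, a group has \emph{type $F_n$}, meaning that it has a classifying space with finite $n$-skeleton, exactly when it is finitely presented and of type $FP_n$.

We study these properties for groups of piecewise transformations. Suppose that a group $Q$ acts minimally on a locally compact Cantor space $Y$, and that $T\subseteq Y$ is compact and open. The homeomorphisms of $T$ that agree locally with elements of $Q$ form the \emph{topological full group} $\Gamma_T$. It is a locally defined group in the sense of Farley and Hughes \cite{FH}. Thompson's group $V$ and the Brin--Thompson groups arise in this way, and so do the full groups of minimal subshifts.

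The usual method for proving finiteness properties of such groups is due to Brown and Geoghegan \cite{BG}, Brown \cite{Brown87} and Stein \cite{Stein}. Matui \cite{Matui15} applied it to one-sided shifts of finite type, and general sufficient conditions were given by Farley and Hughes \cite{FH}, Li \cite{LiGarside}, and Belk, Hyde and Matucci \cite{BHM}. The finiteness theorems of \cite{FH} assume that the pieces fall into finitely many types. This fails if the action preserves a measure, since there are then pieces of arbitrarily small measure.

Much less is known in the measure-preserving case. Nekrashevych \cite{Nek} proved that expansive actions have finitely generated alternating full groups. Matui \cite{Matui06} showed that these groups are not finitely presented for minimal $\Z$-subshifts. A finitely presented example over $\Z^2$, the first infinite finitely presented simple amenable group, appeared recently in \cite{OAI}. The ordinary homology of $\Gamma_T$ was determined by Li \cite{Li} for all actions with \emph{comparison}. Comparison holds for all purely infinite actions, and for all Cantor actions of amenable groups \cite{GL}.

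Our main result, Theorem \ref{thm:main}, characterizes type $FP_n$ for $\Gamma_T$ and for its commutator subgroup $\Gamma_T'$, for every minimal, topologically free action with comparison. For a subshift $Y\subseteq A^Q$ it says that $G=\Gamma_Y$ or $G=\Gamma_Y'$ has type $FP_n$ if and only if the following hold:
\begin{enumerate}
\item $Q$ has type $FP_n$;
\item the sets $\{q\in Q\mid x_0(q),\dots,x_n(q)\text{ are not all equal}\}$, where $x_0,\dots,x_n\in Y$ are not all equal, are uniformly coarsely $(n-2)$-acyclic;
\item $H_i(G;\Z)$ is finitely generated for $i\leq n$.
\end{enumerate}

We give an application of each implication. If $Y$ is compact and carries an invariant probability measure, then type $FP_n$ forces $H^j(Q;\Z Q)=0$ for all $j<n$ (Theorem \ref{thm:measure}). So no full group over $\Z^d$ has type $FP_{d+1}$, and the group of \cite{OAI} does not have type $FP_3$. On the other hand, the action of the group $QV$ on a space of linear orders yields a simple group of type $F_\infty$ that preserves a probability measure (Theorem \ref{thm:example}). Unlike $V$ \cite{DM}, it has non-atomic invariant random subgroups.

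The proof has two ingredients. The first is a complex that records where an element of $G$ sends a point $x$, and where the points that land near $gx$ came from. If this complex is acyclic, then every cycle in $G$ is a sum of cycles supported away from $x$. Since $x$ is arbitrary, $G$ acts trivially on the first obstruction to finiteness, which therefore comes from ordinary homology. The second ingredient is a direct sum decomposition of this complex, with one summand for each set of points that travel together with $x$. It resembles Davis's formula for the homology of a space with a reflection group action \cite{Davis}.

Two limitations should be mentioned. The criterion is homological, so finite presentability must be checked separately, as we do in our example. Also, we do not treat non-minimal actions, such as those of Houghton's groups, or full groups that do not come from a topologically free group action, such as R\"over's group.

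Section \ref{sec:prelim} contains combinatorial preliminaries. Section \ref{sec:groups} introduces the groups and proves the splitting theorem for embeddings. Section \ref{sec:sep} defines the geometric condition, and Section \ref{sec:tile} relates it to the group. Section \ref{sec:fin} proves the criterion and the two applications.

\section{Combinatorial preliminaries}\label{sec:prelim}

Subsection \ref{sub:rips} fixes the language of coarse acyclicity. Subsection \ref{sub:split} contains an algebraic splitting lemma.

\subsection{Rips complexes}\label{sub:rips}

\begin{definition}[Rips complex]
A \emph{bound} in a group $H$ is a finite symmetric subset $K$ containing $1$. For $A\subseteq H$, let $R_K(A)$ be the simplicial set of tuples $(a_0,\dots,a_p)$ in $A$ such that all $a_ia_j^{-1}$ lie in $K$. The group $H$ acts on $R_K(H)$ by right translation.
\end{definition}

Chain complexes of simplicial sets and simplicial complexes are integral and augmented, with the empty simplex in degree $-1$. Thus their homology is reduced.

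A map $f:A\to H$ is \emph{bounded} if the elements $f(a)a^{-1}$ lie in a finite set. The prism construction shows that $f$ is then homotopic to the inclusion as a map $R_K(A)\to R_{K'}(A\cup fA)$, where $K'$ depends only on $K$ and that finite set.

\begin{definition}[uniform acyclicity]
Consider a family of directed systems of complexes, all indexed by one directed set. The family is \emph{uniformly $m$-acyclic} if for each index $s$ there is $s'\geq s$ such that, in every system of the family, the map from stage $s$ to stage $s'$ is zero on homology in degrees at most $m$. A family of subsets $A\subseteq H$ is \emph{uniformly coarsely $m$-acyclic} if the systems $(R_K(A))_K$ are uniformly $m$-acyclic.
\end{definition}

\begin{theorem}[Brown's criterion \cite{Brown87}]\label{thm:brown}
A group $H$ has type $FP_n$ if and only if the system $(R_K(H))_K$ is uniformly $(n-1)$-acyclic.
\end{theorem}

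\begin{lemma}[unions]\label{lem:unions}
Let $A_s(\lambda)\subseteq H$ be subsets that increase with $s$, and put $A_s(Z)=\bigcup_{\lambda\in Z}A_s(\lambda)$. Suppose that the systems $R_K(A_s(Z))$ with $1\leq\#Z\leq n$ are uniformly $(n-2)$-acyclic. Then so are the systems for all non-empty $Z$, with constants depending only on the given ones.
\end{lemma}

\begin{proof}
Choose stages $(K,s)=t_{-1}\leq t_0\leq\dots\leq t_{n-1}$, each obtained from its predecessor by the hypothesis. Fix $\lambda_0\in Z$. For each $a\in A_s(Z)$, choose $\lambda(a)\in Z$ with $a\in A_s(\lambda(a))$. For a simplex $\sigma$, let $Z_\sigma=\{\lambda_0\}\cup\{\lambda(a)\mid a\in\sigma\}$.

For $i=-1,\dots,n-2$ and each $i$-simplex $\sigma$, choose a chain $\theta\sigma$ in the complex of $Z_\sigma$ at stage $t_{i+1}$ with $\partial\theta\sigma=\sigma-\theta\partial\sigma$. This is possible because the right side is a cycle at stage $t_i$ and $\#Z_\sigma\leq n$. Then $\theta$ is a null-homotopy through degree $n-2$.
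\end{proof}

\subsection{Split coefficient systems}\label{sub:split}

Let $\cI$ be a family of subsets of a finite ordered set, closed under taking subsets. A \emph{coefficient system} $N$ consists of free abelian groups $N(I)$, for $I\in\cI$, and compatible restriction maps $N(I)\to N(J)$ for $J\subseteq I$. It is \emph{split} if there are isomorphisms
\[ N(I)\cong\bigoplus_{J\subseteq I}N_J \]
under which the restrictions become projections. In that case $N_J$ is the subgroup of $N(J)$ killed by all proper restrictions.

Let $\Tot_I$ be the chain complex having $\bigoplus\{N(J)\mid J\subseteq I,\ \#J=i+1\}$ in degree $i$. Its differential is the alternating sum of the restrictions.

\begin{lemma}[a test for splitting]\label{lem:split}
The system $N$ is split if and only if each $\Tot_I$ is exact in degrees at most $\#I-2$.
\end{lemma}

\begin{proof}
If $N$ is split, then $\Tot_I$ is the sum over $J\subseteq I$ of $N_J$ tensored with a shift of the chain complex of the simplex on $I-J$. These summands are exact except for $J=I$, which lies in degree $\#I-1$.

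Conversely, let $N_J\subseteq N(J)$ be the common kernel of the proper restrictions. The quotient $N(J)/N_J$ embeds in a free abelian group, so there is a retraction $N(J)\to N_J$. Restricting and then retracting gives maps $N(I)\to\bigoplus_{J\subseteq I}N_J$ that carry restrictions to projections. Up to signs, the cycles of $\Tot_I$ in degree $\#I-2$ form the group $\varprojlim_{J\subsetneq I}N(J)$. The hypothesis thus gives an exact sequence
\[ 0\to N_I\to N(I)\to\varprojlim_{J\subsetneq I}N(J)\to0 . \]
By induction on $\#I$, the last group is $\bigoplus_{J\subsetneq I}N_J$, and our map is an isomorphism for $I$ as well.
\end{proof}

\section{The group determined by an action}\label{sec:groups}

We define the groups in Subsection \ref{sub:domains} and recall their basic properties in Subsection \ref{sub:known}. Subsection \ref{sub:emb} shows that embeddings form a split coefficient system.

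\subsection{Domains and embeddings}\label{sub:domains}

Let a countable group $Q$ act on a non-empty, second countable, locally compact, totally disconnected Hausdorff space $Y$ without isolated points.

\begin{definition}[domains; embeddings; the group $\Gamma_T$]
A \emph{domain} is a compact open subset of $Y$. A \emph{partition} is a finite partition into non-empty domains. An \emph{embedding} $U\to V$ of domains is an injective map that agrees near each point with an element of $Q$. It is \emph{proper} if it is not onto.

For a non-empty domain $T$, let $\Gamma_T$ be the group of bijective embeddings $T\to T$, and let $\Gamma_T'$ be its commutator subgroup. If $U\subseteq T$, we regard $\Gamma_U$ as a subgroup of $\Gamma_T$.
\end{definition}

Let $\cM$ be the set of non-zero invariant Radon measures on $Y$. We write $|U|$ for the function $\mu\mapsto\mu(U)$ on $\cM$. Inequalities between such functions are meant pointwise, so they are vacuously true if $\cM=\emptyset$.

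\begin{convention}\label{conv}
We assume from now on that the action
\begin{enumerate}
\item is \emph{minimal}: every orbit is dense;
\item is \emph{topologically free}: no $q\neq1$ fixes a non-empty open set pointwise;
\item has \emph{comparison}: if $U,V$ are domains with $V\neq\emptyset$ and $|U|<|V|$, then there is an embedding $U\to V$.
\end{enumerate}
\end{convention}

The embedding in (3) can be chosen proper. This is automatic if $\cM\neq\emptyset$, and otherwise we first shrink $V$.

\begin{example}[Thompson's group $V$]
Let $Y=\mathbb F_2((t))$ and $T=\mathbb F_2[[t]]$, and let $Q$ consist of the maps $y\mapsto t^ky+p$ with $p\in\mathbb F_2[t,t^{-1}]$. Then $\cM=\emptyset$ and $\Gamma_T=V$. Products of this action give the Brin--Thompson groups.
\end{example}

A domain $U$ is \emph{small in $T$} if $U\subsetneq T$ and $8|U|<|T|$.

\begin{lemma}[division]\label{lem:divide}
For each $m\geq1$, a non-empty domain $U$ has a partition $W_1,\dots,W_m$ with $|W_1|\leq\dots\leq|W_m|\leq2|W_1|$. In particular, $U$ has a partition into sets that are small in $U$.
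\end{lemma}

\begin{proof}
Some non-empty domain $B$ has $m$ disjoint translates in $U$. By minimality, the rest of $U$ is covered by finitely many translates of $B$. Thus $U=\coprod_lq_lB_l$, where each $B_l\subseteq B$ is a domain and $B_l=B$ for $l\leq m$. For each atom $A$ of the Boolean algebra of subsets of $B$ generated by the $B_l$, at least $m$ indices $l$ satisfy $A\subseteq B_l$. Distribute the corresponding sets $q_lA$ among $W_1,\dots,W_m$ as evenly as possible, giving the surplus to the last ones.
\end{proof}

\subsection{Generation and homology}\label{sub:known}

Three embeddings $e_1,e_2,e_3:P\to T$ with disjoint images determine a \emph{$3$-cycle}. It sends $e_i(y)$ to $e_{i+1}(y)$, with indices modulo $3$, and fixes all other points. It is the commutator of two involutions supported in the union of the images. The next lemma is standard; compare \cite{Matui15,OAI}.

\begin{lemma}[extension]\label{lem:extend}
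If $P$ is small in $T$, then every proper embedding $e:P\to T$ extends to a product of $3$-cycles. The $3$-cycles generate $\Gamma_T'$.
\end{lemma}

\begin{proof}
Comparison gives embeddings $f_1,f_1',f_2,f_2':P\to T$ with disjoint images, the first two missing $P$ and the last two missing $e(P)$. Successive $3$-cycles carry the inclusion of $P$ to $f_1$, then to $f_2$, and then to $e$.

Let $A\subseteq\Gamma_T'$ be the normal subgroup generated by the $3$-cycles. Suppose that $g\in\Gamma_U$ with $U\subseteq T$. By Lemma \ref{lem:divide}, there is a non-empty $P$ that is small in $U$ and has $|P|\geq|U|/64$. Extending $g|_P$ inside $U$ shows that $g$ is congruent modulo $A$ to an element of $\Gamma_{U-P}$. Iterating, we find that every coset of $A$ contains an element supported in a small set. By the first assertion, one of any two such elements can be conjugated off the support of the other. Hence $\Gamma_T/A$ is abelian.
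\end{proof}

In view of this lemma, Theorems 1.1 and 1.2 of \cite{Nek} take the following form.

\begin{theorem}[Nekrashevych]\label{thm:nek}
The group $\Gamma_T'$ is simple. It is finitely generated if there are finitely many bijective embeddings between domains in $T$ whose products and inverses generate a basis for the topology of the groupoid of germs on $T$.
\end{theorem}

\begin{theorem}[Li {\cite[Sections 1 and 5]{Li}}]\label{thm:li}
For non-empty domains $U\subseteq T$, the inclusions $\Gamma_U\to\Gamma_T$ and $\Gamma_U'\to\Gamma_T'$ induce isomorphisms on integral homology. There is a connective spectrum $\mathbb K$ with homology $H_*(Q;C_c(Y,\Z))$ such that $\Gamma_T$ has the homology of $\Omega_0^\infty\mathbb K$, and $\Gamma_T'$ has the homology of the universal cover of $\Omega^\infty_0\mathbb K$.
\end{theorem}

\begin{remark}\label{rem:li}
The statement in degree one gives $\Gamma_T'\cap\Gamma_U=\Gamma_U'$. By Serre's theorem, a connected $H$-space has finitely generated homology through degree $n$ exactly when it has finitely generated homotopy through degree $n$. Thus, if $H_i(\Gamma_T)$ is finitely generated for $i\leq n$, then so is $H_i(\Gamma_T')$. Both statements hold if $H_i(Q;C_c(Y,\Z))$ is finitely generated for $i\leq n$.
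\end{remark}

\subsection{Complexes of embeddings}\label{sub:emb}

A finite family $\cU$ of disjoint non-empty domains \emph{fits} in a non-empty domain $V$ if $2|\bigcup\cU|<|V|$. Let $N(\cU)$ be the free abelian group on the proper embeddings $\bigcup\cU\to V$. In particular, $N(\emptyset)=\Z$. Restriction of embeddings makes $N$ a coefficient system.

Let $\Delta(\cU,V)$ be the simplicial complex whose simplices are the proper embeddings $\bigcup\cU'\to V$ with $\cU'\subseteq\cU$. Its chain complex is $\Tot_{\cU}$. It is an analogue of a chessboard complex \cite{BLVZ}, with pieces of unequal size.

\begin{proposition}[embeddings are split]\label{prop:emb}
If $\cU$ fits in $V$, then $\Delta(\cU,V)$ is $(\#\cU-2)$-acyclic. Consequently, $N$ is split on the subfamilies that fit in $V$ of any finite family of disjoint non-empty domains.
\end{proposition}

\begin{proof}
The second statement follows from the first by Lemma \ref{lem:split}. We prove the first by induction on $\#\cU$, the empty case being vacuous.

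Pick $U\in\cU$. It is covered by finitely many translates of each other member of $\cU$. So Lemma \ref{lem:divide}, with $m$ large, partitions $U$ into sets with $|W_1|\leq\dots\leq|W_m|\leq|U'|$ for all other $U'\in\cU$. Let $\widehat\cU$ be the resulting refinement of $\cU$.

We claim that $\Delta(\cW,V')$ is $(r-2)$-acyclic whenever $\cW\subseteq\widehat\cU$ has $r$ members and fits in $V'$. Granting this, $N$ is split on the subfamilies of $\widehat\cU$. Collecting the summands $N_J$ according to the members of $\cU$ that meet $\bigcup J$ splits $N$ on the subfamilies of $\cU$. Lemma \ref{lem:split} then completes the induction.

We prove the claim by induction on $r$. If $\cW$ contains no $W_j$, the outer induction applies. Otherwise $\cW$ has a member $W$ with $|W|\leq|W'|$ for all $W'\in\cW$. Let $c$ be a cycle of degree at most $r-2$. Choose a proper embedding $f:W\to V'$ whose image $R$ satisfies $R\cup\im\sigma\neq V'$ for all simplices $\sigma$ of $c$. If $\cM\neq\emptyset$, any $f$ will do. If $\cM=\emptyset$, we make $R$ miss one point of each $V'-\im\sigma$.

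Filter the subcomplex $\{\sigma\mid R\cup\im\sigma\neq V'\}$ by the number $j$ of vertices whose images meet $R$. The bottom term is $\Delta(\cW,V'-R)$. The $j$th quotient is a sum over the simplices $\beta$ with $j$ vertices, all of which meet $R$. The summand for $\beta$ is the chain complex of
\[ \Delta(\cW_\beta,\ V'-R-\im\beta), \]
shifted up by $j$, where $\cW_\beta$ consists of the $r-j$ members not used by $\beta$. For $j\geq1$ we have $|R|\leq|\im\beta|$, so $\cW_\beta$ fits in this target. By induction, the quotient is exact in degrees at most $r-2$. Hence $c$ is homologous to a cycle in $\Delta(\cW,V'-R)$.

The quotient of that complex by $\Delta(\cW-\{W\},V'-R)$ is a sum over the proper embeddings $v:W\to V'-R$. The summands are the chain complexes of $\Delta(\cW-\{W\},V'-R-\im v)$, shifted up by one, and they are again exact in degrees at most $r-2$. So $c$ is homologous to a cycle in $\Delta(\cW-\{W\},V'-R)$. This cycle bounds its cone with apex $f$.
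\end{proof}

\section{The separation condition}\label{sec:sep}

This section defines the geometric condition in our criterion and reformulates it in terms of chain complexes. We fix a non-empty domain $T$.

\subsection{Scales and separation sets}

For a partition $\cP$ of $T$, let $\cP(y)$ be the member containing $y$.

\begin{definition}[scales; tiles; separation sets]
A \emph{scale} is a pair $s=(K,\cP)$, where $K$ is a bound in $Q$ and $\cP$ is a partition of $T$. Scales are directed by enlarging $K$ and refining $\cP$. For $x\in T$, let
\[ \Lambda(x)=\{q\in Q\mid qx\in T\}. \]
The \emph{tile} of $q\in\Lambda(x)$ is the neighborhood $\tau_\cP(q)=q^{-1}\cP(qx)$ of $x$. The \emph{separation set} of $Z\subseteq Y$ is
\[ D_\cP(x,Z)=\{q\in\Lambda(x)\mid Z\not\subseteq\tau_\cP(q)\}. \]
\end{definition}

\begin{definition}[the separation condition]\label{def:Sn}
Let $n\geq1$. The action satisfies $(S_n)$ if
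\begin{enumerate}
\item the systems $R_K(\Lambda(x))$, for $x\in T$, are uniformly $(n-1)$-acyclic, and
\item the systems $R_K(D_\cP(x,Z))$, for $x\in T$ and $Z\subseteq Y-\{x\}$ with $1\leq\#Z\leq n$, are uniformly $(n-2)$-acyclic.
\end{enumerate}
\end{definition}

By Lemma \ref{lem:unions}, part (2) then holds for all non-empty $Z\subseteq Y-\{x\}$. Replacing $(x,Z)$ by $(qx,qZ)$ translates all of these sets on the right by $q^{-1}$.

\begin{lemma}[independence of $T$]\label{lem:morita}
Condition $(S_n)$ does not depend on $T$.
\end{lemma}

\begin{proof}
It suffices to compare domains $T\subseteq T'$. By minimality and translation, we need only consider $x\in T$. Choose a locally constant $\kappa:T'\to Q$ with $\kappa(y)y\in T$ for all $y$, and with $\kappa=1$ on $T$. Then $q\mapsto\kappa(qx)q$ is a bounded retraction of the set $\Lambda(x)$ for $T'$ onto that for $T$.

Given a partition $\cP'$ of $T'$, choose a partition $\cP$ of $T$ such that $\cP(\kappa(y)y)\subseteq\kappa(y)\cP'(y)$ for all $y\in T'$. The retraction then maps $D_{\cP'}(x,Z)$ into $D_\cP(x,Z)$. In the other direction, $D_\cP(x,Z)\subseteq D_{\cP''}(x,Z)$ for any partition $\cP''$ of $T'$ containing $\cP$. After an increase of scale independent of $x$ and $Z$, these maps are homotopy inverses.
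\end{proof}

\begin{example}[subshifts]\label{ex:subshift}
Let $T=Y\subseteq A^Q$ be a subshift, with $(qx)(p)=x(pq)$. Then $\Lambda(x)=Q$, so (1) says that $Q$ has type $FP_n$. Let $E$ be the set of sites at which the members of $Z\cup\{x\}$ do not all agree. If $\cP$ is the partition by patterns on a bound $\Phi$, then $D_\cP(x,Z)=\Phi E$, which has a bounded retraction onto $E$. So (2) says that the sets $E$ are uniformly coarsely $(n-2)$-acyclic.
\end{example}

\begin{example}[free groups]
Let a free group of finite rank at least two act on its boundary, and partition the boundary by prefixes of a given length. Then $D_\cP(x,Z)^{-1}$ is a neighborhood of the convex hull of $Z\cup\{x\}$ in the Cayley tree. This is a subtree, so $(S_n)$ holds for all $n$.
\end{example}

\subsection{Relative chain complexes}

A partition $\cP'$ of $T$ is \emph{$K$-subordinate} to $\cP$ if $k\cP'(y)\subseteq\cP(ky)$ whenever $k\in K$ and $y,ky\in T$. Such partitions exist: it is enough that each $T\cap k^{-1}P$, for $k\in K$ and $P\in\cP$, be a union of members of $\cP'$. We then have
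\begin{equation}\label{eq:sub}
\tau_{\cP'}(q)\subseteq\tau_\cP(kq)\qquad\text{for }k\in K\text{ and }q,kq\in\Lambda(x).
\end{equation}
Given a scale $s=(K,\cP)$ and a simplex $\sigma$ of $R_K(\Lambda(x))$, put
\[ U_\sigma=\bigcup_{q\in\sigma}\tau_\cP(q). \]

\begin{convention}
From now on we use only scales $(K,\cP)$ in which $\cP$ is $K$-subordinate to a partition into small sets. These scales are cofinal. By \eqref{eq:sub}, the set $qU_\sigma$ is small in $T$ for each vertex $q$ of $\sigma$.
\end{convention}

\begin{definition}[the complexes $C_s(x,Z)$]
Let $C_s(x,Z)$ be the quotient of the chain complex of $R_K(\Lambda(x))$ by the span of the simplices $\sigma$ with $Z\not\subseteq U_\sigma$. For $L\subseteq Q$, let $C^L_s(x,Z)$ be the subcomplex spanned by the simplices with vertices in $L$.
\end{definition}

The empty simplex survives only if $Z=\emptyset$. Adding $x$ to a non-empty $Z$ does not change the complex.

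\begin{lemma}[a reformulation]\label{lem:relative}
Condition $(S_n)$ holds if and only if the systems $C_s(x,Z)$, for $x\in T$ and finite $Z\subseteq Y-\{x\}$, are uniformly $(n-1)$-acyclic.
\end{lemma}

\begin{proof}
The case $Z=\emptyset$ is part (1) of $(S_n)$. If $Z\neq\emptyset$ and $\cP'$ is $K$-subordinate to $\cP$, then \eqref{eq:sub} gives quotient maps
\[ C_{(K,\cP)}(x,Z)\to C_*\bigl(R_K(\Lambda(x)),R_K(D_\cP(x,Z))\bigr)\to C_{(K,\cP')}(x,Z). \]
So we may replace $C_s(x,Z)$ by the middle term. Given (1), the long exact sequence of the pair shows that these systems are uniformly $(n-1)$-acyclic exactly when the systems $R_K(D_\cP(x,Z))$ are uniformly $(n-2)$-acyclic.
\end{proof}

\begin{lemma}[uniform fillings]\label{lem:fill}
Suppose that $C_s(x,Z)\to C_{s'}(x,Z)$ is zero on $H_i$ for all $x\in T$ and all finite $Z\subseteq Y-\{x\}$. Let $L\subseteq Q$ be finite, and let $\cW$ be a partition of $T$. Then there is a finite $L'\supseteq L$ such that
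\[ C^L_s(x,Z)\to C^{L'}_{s'}(x,Z) \]
is zero on $H_i$ for all $x\in T$ and all $Z\subseteq Y$ with $Z\not\subseteq\cW(x)$.
\end{lemma}

\begin{proof}
The source is zero unless $Z\subseteq L^{-1}T$. Choose a point $z_0\in Z-\cW(x)$, and a point of each non-empty set $Z-U_\sigma$ with $\sigma$ in $L$. These points form a set $Z'$ such that $C_s^L(x,Z')=C^L_s(x,Z)$ and $C^{L'}_{s'}(x,Z)$ is a quotient of $C^{L'}_{s'}(x,Z')$. We may therefore assume that $Z=\{z_0,\dots,z_m\}$, where $m=2^{\#L}$.

The tuples $(x,z_0,\dots,z_m)\in T\times(L^{-1}T)^{m+1}$ with $z_0\notin\cW(x)$ form a compact space. For each tuple some $L'$ works, because $H_i(C^L_s(x,Z))$ is finitely generated. For fixed $L'$, the two complexes and the map between them are locally constant in the tuple. Compactness gives a single $L'$.
\end{proof}

\section{Tile complexes}\label{sec:tile}

Tile complexes lie between the group and the complexes $C_s(x,Z)$. Subsection \ref{sub:tile} compares them with the latter, and Subsection \ref{sub:carriers} compares them with the group.

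\subsection{Acyclicity of tile complexes}\label{sub:tile}

\begin{definition}[tile complex]
For $s=(K,\cP)$ and $x\in T$, let $\cT_s(x)$ be the simplicial set of pairs $(\sigma,e)$, where $\sigma$ is a simplex of $R_K(\Lambda(x))$ and $e:U_\sigma\to T$ is a proper embedding that is the identity near $x$. The face maps, and the maps to larger scales, restrict $e$.
\end{definition}

A simplex of $\cT_s(x)$ is determined by its vertices.

\begin{proposition}[acyclicity of tile complexes]\label{prop:tile}
Condition $(S_n)$ holds if and only if the systems $\cT_s(x)$, for $x\in T$, are uniformly $(n-1)$-acyclic.
\end{proposition}

\begin{proof}
We begin with a decomposition. Fix scales $s\leq s'$, a point $x$, finite sets $L\subseteq L'\subseteq Q$, and a small neighborhood $W$ of $x$ in $T$. The tiles of the elements of $L'\cap\Lambda(x)$, at both scales, cut the part of their union outside $W$ into a finite family $\cU$ of disjoint domains. For $\sigma$ in $L'$, at either scale, $U_\sigma-W$ is the union of a subfamily $\cU_\sigma$ that fits in $T-W$.

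Let $N$ be the coefficient system of proper embeddings into $T-W$. Extending embeddings by the identity on $U_\sigma\cap W$ identifies $\bigoplus_{\sigma\text{ in }L}N(\cU_\sigma)$ with a subcomplex of the chain complex of $\cT_s(x)$. For $J\subseteq\cU$, let $Z_J$ contain one point from each member of $J$. Then $J\subseteq\cU_\sigma$ exactly when $Z_J\subseteq U_\sigma$. Proposition \ref{prop:emb} therefore gives an isomorphism of chain complexes
\begin{equation}\label{eq:decomp}
\bigoplus_{\sigma\text{ in }L}N(\cU_\sigma)\ \cong\ \bigoplus_JN_J\otimes C^L_s(x,Z_J).
\end{equation}
The same splitting gives such an isomorphism for $(s',L')$, and the two are compatible.

Assume $(S_n)$. Given $s$, choose $s'$ by Lemma \ref{lem:relative}. Let $y$ be an $i$-cycle of $\cT_s(x)$ with $i<n$, lying over a finite set $L$. Choose $W$ inside all the tiles that occur in $y$, and so that all the embeddings in $y$ are the identity on $W$. Take $L'$ from Lemma \ref{lem:fill} with $\cW=\{W,T-W\}$, and enlarge it so that it also works for $C_s^L(x,\emptyset)$. Then $y$ lies in the complex \eqref{eq:decomp}. Each $N_J$ is free, and each $Z_J$ is disjoint from $W$. So the homology of every summand in degree $i$ dies at $(s',L')$, and $y$ bounds in $\cT_{s'}(x)$.

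Conversely, suppose that $\cT_s(x)\to\cT_{s'}(x)$ is zero on $H_i$. Let $Z\subseteq Y-\{x\}$ be finite, and let $c\neq0$ be an $i$-cycle of $C^L_s(x,Z)$. Take $L'=L$ and $W$ disjoint from $Z$. Let $J$ consist of the members of $\cU$ that meet $Z$. Since $c\neq0$, the family $J$ covers $Z$ and fits in $T-W$, and $C_s^L(x,Z_J)=C^L_s(x,Z)$.

Choose proper embeddings $e,e':\bigcup J\to T-W$ with disjoint images. For $I\subseteq J$, let $e_I$ agree with $e'$ on $\bigcup I$ and with $e$ elsewhere. The element $t=\sum_I(-1)^{\#I}e_I$ is killed by all proper restrictions, so $t\in N_J$. Under \eqref{eq:decomp}, $t\otimes c$ is a cycle of $\cT_s(x)$.

At every scale there is a chain map from the tile complex to $C(x,Z)$ that sends $(\sigma,f)$ to $\sigma$ if $Z\subseteq U_\sigma$ and $f|_Z=e|_Z$, and to zero otherwise. These maps commute with change of scale. They send $t\otimes c$ to $c$, because $e_I|_Z=e|_Z$ only for $I=\emptyset$. Hence $c$ bounds in $C_{s'}(x,Z)$, and Lemma \ref{lem:relative} applies.
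\end{proof}

\subsection{Moving cycles off a point}\label{sub:carriers}

In this subsection, either $G_U=\Gamma_U$ for all $U$, or $G_U=\Gamma_U'$ for all $U$. We write $G=G_T$.

\begin{proposition}[moving cycles off a point]\label{prop:move}
Let $n\geq0$, and suppose that $G_U$ has type $FP_n$ for every non-empty domain $U\subsetneq T$.
\begin{enumerate}
\item If $G$ has type $FP_{n+1}$, then $(S_{n+1})$ holds.
\item If $(S_{n+1})$ holds, then for each bound $\Sigma$ in $G$ there are a bound $\Sigma'$ and a partition $\cQ$ of $T$ into small sets with the following property. For every $x\in T$, each $n$-cycle of $R_\Sigma(G)$ is homologous in $R_{\Sigma'}(G)$ to a finite sum $\sum_jz_jh_j$, where $h_j\in G$ and $z_j$ is an $n$-cycle of $R_{\Sigma'}(G_{T-\cQ(h_jx)})$.
\end{enumerate}
\end{proposition}

\begin{proof}
We construct maps in both directions between the Rips complexes of $G$ and the tile complexes. All bounds and scales will be independent of $x$.

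\smallskip\noindent\emph{The map $\pi$.}
Call $s=(K,\cP)$ \emph{adapted} to $\Sigma$ if each element of $\Sigma$ agrees with an element of $K$ on each member of $\cP$. Let $(g_0,\dots,g_p)$ be a simplex of $R_\Sigma(G)$, let $q_i\in Q$ agree with $g_i$ near $x$, and put $\sigma=(q_0,\dots,q_p)$. If $s$ is adapted, then $g_jg_i^{-1}$ agrees with $q_jq_i^{-1}\in K$ on $\cP(q_ix)$. So the maps $g_i^{-1}q_i$ are all defined on $U_\sigma$ and agree there. Their common restriction $e$ is proper, since $q_0U_\sigma$ is small. Sending the simplex to $(\sigma,e)$ defines a simplicial map
\[ \pi:R_\Sigma(G)\to\cT_s(x), \]
which is compatible with change of scale.

\smallskip\noindent\emph{Carriers.}
Fix any scale $s=(K,\cP)$. For a vertex $v=(q,e)$ of $\cT_s(x)$ and a partition $\cQ$ refining $\cP$, let
\[ G(v,\cQ)=\{g\in G\mid ge=q\text{ on }\tau_\cQ(q)\}. \]
This set is non-empty by Lemma \ref{lem:extend}. By Remark \ref{rem:li}, it is a coset $G_{T-\cQ(qx)}h$, and $hx=qx$. For a pair $c=(\Sigma,\cQ)$ and a simplex $\alpha$ of $\cT_s(x)$, put
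\[ E_c(\alpha)=R_\Sigma\Bigl(\,\bigcup_{v\in\alpha}\Sigma\,G(v,\cQ)\Bigr). \]
This complex increases with $c$ and with $\alpha$. We claim:
\begin{itemize}
\item[$(*)$] For each $c$ there is $c'=(\Sigma',\cQ')\geq c$ such that, for all $\alpha$, every cycle of $E_c(\alpha)$ is homologous in $E_{c'}(\alpha)$ to a cycle on a single coset $G(v,\cQ')$. If its degree is less than $n$, it bounds in $E_{c'}(\alpha)$.
\end{itemize}

Let $\cQ'$ be $K$-subordinate to $\cQ$. For all $k\in K$ and $P\in\cQ'$ such that $kP$ lies in a member of $\cQ$, choose an element of $G$ that agrees with $k$ on $P$. Let $\Phi$ be the finite set of these elements. If $v$ and $w$ are vertices of $\alpha$, then \eqref{eq:sub} gives $G(w,\cQ)\subseteq\Phi\,G(v,\cQ')$. So the vertex set of $E_c(\alpha)$ lies in $\Sigma\Phi\,G(v,\cQ')$, and it has a bounded map to $G(v,\cQ')$. This proves the first assertion. The second follows from Theorem \ref{thm:brown}, applied to the finitely many groups $G_{T-P}$ with $P\in\cQ'$.

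\smallskip\noindent\emph{The map $\rho$.}
Given $c_0=(\Sigma_0,\cP)$, use $(*)$ repeatedly to obtain $c_0\leq c_1\leq\dots\leq c_{n+1}$, with $c_i=(\Sigma_i,\cQ_i)$. Choose $\rho v\in G(v,\cP)$ for each vertex $v$. By $(*)$, this extends to a chain map $\rho$, defined in degrees at most $n$, such that $\rho\alpha$ is a chain of $E_{c_i}(\alpha)$ for each $i$-simplex $\alpha$ of $\cT_s(x)$.

\smallskip\noindent\emph{Proof of (1).}
Given $s$, construct $\rho$. Choose $\Sigma'\supseteq\Sigma_n$ so that all cycles of $R_{\Sigma_n}(G)$ of degree at most $n$ bound in $R_{\Sigma'}(G)$. Let $K_1$ be a bound in $Q$ such that the elements of $\Sigma_n$ agree locally with elements of $K_1$. Choose $s'=(K',\cP')\geq s$ adapted to $\Sigma'$, with $K'\supseteq K_1KK_1$ and with $\cP'$ being $K_1$-subordinate to $\cQ_n$. For each cycle $y$ of $\cT_s(x)$ of degree at most $n$, the cycle $\pi\rho y$ bounds in $\cT_{s'}(x)$.

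For $\alpha=(\sigma,e)$, let $B(\alpha)\subseteq\cT_{s'}(x)$ consist of all tuples in $K_1\sigma\cap\Lambda(x)$, each paired with the restriction of $e$. This makes sense by \eqref{eq:sub}. The complex $B(\alpha)$ is acyclic and increases with $\alpha$, and it contains the image of $\alpha$.

It also contains $\pi E_{c_n}(\alpha)$. Indeed, let $g=\phi g'$, where $\phi\in\Sigma_n$ and $g'\in G(v,\cQ_n)$ for a vertex $v$ of $\alpha$ over $q$. Let $\phi$ agree with $k\in K_1$ near $qx$. Then $\phi^{-1}$ agrees with $k^{-1}$ on $\cP'(kqx)$, so $g^{-1}kq=(g')^{-1}q=e$ on $\tau_{\cP'}(kq)$.

By the acyclic carrier lemma, $y$ is homologous to $\pi\rho y$ in $\cT_{s'}(x)$, and so it bounds there. Now apply Proposition \ref{prop:tile}.

\smallskip\noindent\emph{Proof of (2).}
By Proposition \ref{prop:tile}, there is a scale $s$ adapted to $\Sigma$ such that $\pi:R_\Sigma(G)\to\cT_s(x)$ is zero on $H_n$. Construct $\rho$ with $\Sigma_0=\Sigma$. Each simplex $\gamma$ of $R_\Sigma(G)$ lies in $E_{c_0}(\pi\gamma)$. For $0\leq i<n$ and each $i$-simplex $\gamma$, use $(*)$ to choose a chain $\theta\gamma$ in $E_{c_{i+1}}(\pi\gamma)$ with
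\[ \partial\theta\gamma=\gamma-\rho\pi\gamma-\theta\partial\gamma , \]
where $\theta=0$ in degree $-1$. For $i=n$, the right side is an $n$-cycle $\zeta(\gamma)$ of $E_{c_n}(\pi\gamma)$.

Let $z$ be an $n$-cycle, and write $\pi z=\partial b$. Then $z=\zeta(z)+\rho\partial b$. Thus $z$ is a linear combination of cycles $\zeta(\gamma)$ and $\rho\partial\alpha$, each lying in one of the complexes $E_{c_n}(\cdot)$. The first assertion of $(*)$ finishes the proof, with $(\Sigma',\cQ)=c_{n+1}$.
\end{proof}

\section{Finiteness properties of groups}\label{sec:fin}

Subsection \ref{sub:main} proves the criterion. Subsection \ref{sub:measure} uses its necessity, and Subsections \ref{sub:orders} and \ref{sub:fp} use its sufficiency.

\subsection{A necessary and sufficient condition for type $FP_n$}\label{sub:main}

\begin{lemma}[the first obstruction is a trivial module]\label{lem:trivial}
Let $n\geq1$. Suppose that $(S_{n+1})$ holds and that every $\Gamma_U'$ has type $FP_n$. Let $G=\Gamma_T'$. For each bound $\Sigma$ there is a bound $\Sigma''$ such that $G$ acts trivially on the image of $H_n(R_\Sigma(G))$ in $H_n(R_{\Sigma''}(G))$.
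\end{lemma}

\begin{proof}
Let $x_1,x_2,x_3\in T$, and apply Proposition \ref{prop:move}(2) at $x_1$. Consider a resulting term $z_jh_j$, and put $P=\cQ(h_jx_1)$. If $h_jx_2\notin P$, apply the proposition again to $z_j$, in the domain $T-P$ and at the point $h_jx_2$. Lemma \ref{lem:morita} allows this, and the new translating elements fix $P$ pointwise. Then treat $x_3$ in the same way.

We obtain a bound $\Sigma'$ and a finite set $\cU$ of non-empty domains $U\subsetneq T$, both independent of the three points, with the following property. Every $n$-cycle $z$ of $R_\Sigma(G)$ is homologous in $R_{\Sigma'}(G)$ to a sum $\sum z_jh_j$, where $z_j$ is a cycle of $R_{\Sigma'}(\Gamma'_{T-U_j})$, $U_j\in\cU$, and $h_jx_1,h_jx_2,h_jx_3\in U_j$.

Fix a finite generating set of each $\Gamma_U'$ with $U\in\cU$. A generator $a$ of $\Gamma'_{U_j}$ commutes with $\Gamma'_{T-U_j}$, so $z_ja=az_j$. Left multiplication by $a$ is a bounded map. So there is a single $\Sigma''$ such that $\Gamma_{U_j}'$ always fixes the class of $z_j$ in $R_{\Sigma''}(G)$. The class of $z$ is then fixed by $\Gamma_W'$, where $W=\bigcap_jh_j^{-1}U_j$ is a neighborhood of $\{x_1,x_2,x_3\}$.

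The three points were arbitrary. By compactness, every $3$-cycle is a product of $3$-cycles that are each supported in such a set $W$. Lemma \ref{lem:extend} shows that $G$ fixes the class of $z$.
\end{proof}

\begin{theorem}[groups of type $FP_n$]\label{thm:main}
Let $Q$ act on $Y$ as in Convention \ref{conv}, let $T$ be a non-empty domain, and let $G$ be $\Gamma_T$ or $\Gamma_T'$. For each $n\geq1$, the following are equivalent:
\begin{enumerate}
\item $G$ has type $FP_n$;
\item the action satisfies $(S_n)$, and $H_i(G;\Z)$ is finitely generated for all $i\leq n$.
\end{enumerate}
In particular, these properties do not depend on $T$. If $G$ is finitely presented, they are equivalent to type $F_n$.
\end{theorem}

\begin{proof}
Condition (2) is independent of $T$, by Lemma \ref{lem:morita} and Theorem \ref{thm:li}. We use induction, for all $T$ at once. Let $n\geq0$, and assume the theorem for all positive integers up to $n$.

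Suppose that $G$ has type $FP_{n+1}$. Its homology is then finitely generated through degree $n+1$. By induction, the corresponding group of every other domain has type $FP_n$. So $(S_{n+1})$ holds by Proposition \ref{prop:move}(1).

For the converse, it suffices to treat $G=\Gamma_T'$. Indeed, if $\Gamma_T$ satisfies (2), then so does $\Gamma_T'$ by Remark \ref{rem:li}, and $\Gamma_T/\Gamma_T'$ is a finitely generated abelian group.

First let $n=0$. By $(S_1)$, there is a scale $(K,\cP)$ such that, for all $x$, the complex $R_K(\Lambda(x))$ is connected and $\bigcap_q\tau_\cP(q)=\{x\}$. Consider the restrictions of the elements $k\in K$ to the sets $P\cap k^{-1}P'$, for $P,P'\in\cP$. Each $q\in\Lambda(x)$ agrees near $x$ with a product $f$ of these maps whose domain lies in $\tau_\cP(q)$. The products of the maps $f^{-1}f$ are identity maps on a basis of neighborhoods of $x$. So $G$ is finitely generated by Theorem \ref{thm:nek}.

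Now let $n\geq1$. By induction, every $\Gamma_U'$ has type $FP_n$. Choose a free resolution $F_*\to\Z$ over $\Z G$ that is finitely generated through degree $n$, and let $M=\ker(F_n\to F_{n-1})$. The exact sequence
\[ 0\to H_{n+1}(G)\to M_G\to(F_n)_G \]
shows that the group $M_G$ of coinvariants is finitely generated.

Let $\Sigma$ be a bound, and let $EG$ be the acyclic union of all the Rips complexes of $G$. Choose equivariant augmented chain maps $a:C_*(R_\Sigma(G))\to F_*$ and $b:F_*\to C_*(EG)$. Then $ba$ is equivariantly homotopic to the inclusion. In degrees at most $n$, both $b$ and the homotopy take values in some $R_{\Sigma_1}(G)$. So the image of $H_n(R_\Sigma(G))$ in $H_n(R_{\Sigma_1}(G))$ lies in the image of $M$.

By Lemma \ref{lem:trivial}, the map $M\to H_n(R_{\Sigma_2}(G))$ factors through $M_G$ for some $\Sigma_2\supseteq\Sigma_1$. Its image is therefore a finitely generated abelian group, which dies in some $R_{\Sigma_3}(G)$. Theorem \ref{thm:brown} shows that $G$ has type $FP_{n+1}$.
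\end{proof}

Together with Example \ref{ex:subshift}, this proves the statement about subshifts in the introduction.

\subsection{Actions with an invariant measure}\label{sub:measure}

\begin{theorem}[an obstruction from invariant measures]\label{thm:measure}
Suppose that $Y$ is compact and has an invariant probability measure $\mu$. If $\Gamma_Y$ or $\Gamma_Y'$ has type $FP_n$, then $Q$ has type $FP_n$ and $H^j(Q;\Z Q)=0$ for all $j<n$.
\end{theorem}

\begin{proof}
Take $T=Y$, so that $\Lambda(x)=Q$. Condition $(S_n)$ holds by Theorem \ref{thm:main}, so $Q$ has type $FP_n$.

Let $j<n$. A class in $H^j(Q;\Z Q)$ is represented by an integer-valued cocycle $\varphi$ on $EQ$ that has finite support on each $R_K(Q)$. A free resolution that is finitely generated through degree $n$ maps, in those degrees, into some $R_{K_0}(Q)$. It therefore suffices to show that the restriction of $\varphi$ to $R_{K_0}(Q)$ is the coboundary of a finitely supported cochain. (For $j=0$, we must show that $\varphi=0$.)

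Choose scales $s_0\leq\dots\leq s_{j+1}$, where $s_0$ has bound $K_0$ and each scale is obtained from its predecessor by Lemma \ref{lem:relative}. Fix $x\in Y$. At scale $s_{j+1}$, only finitely many $j$-simplices $\sigma$ have $\varphi(\sigma)\neq0$. Let $Z$ be a domain that contains $x$ and lies in all of the corresponding sets $U_\sigma$. Then $\varphi$ descends to a cocycle on $C_{s_{j+1}}(x,Z)$.

Let $\cW$ be a partition of $Y$ into sets of measure less than $\mu(Z)$. Since $\mu$ is invariant, $qZ\not\subseteq\cW(qx)$ for every $q\in Q$. So Lemma \ref{lem:fill} applies to all of the translates $(qx,qZ)$ at once.

Put $\theta=0$ in degree $-1$. For $i=0,\dots,j$ and each $i$-simplex $\sigma=(q_0,\dots,q_i)$ of $R_{K_0}(Q)$, we choose a chain $\theta\sigma$ of $C_{s_{i+1}}(x,Z)$ with $\partial\theta\sigma=\sigma-\theta\partial\sigma$. To do so, translate the right side by $q_0^{-1}$, fill it by Lemma \ref{lem:fill}, and translate back. By induction, the vertices of $\theta\sigma$ lie in $L_iq_0$, for a finite set $L_i$ independent of $\sigma$.

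It follows that $\varphi\theta$ is a finitely supported $(j-1)$-cochain, and that $\varphi(\sigma)=\varphi\theta(\partial\sigma)$ for every $j$-simplex $\sigma$ of $R_{K_0}(Q)$.
\end{proof}

\begin{corollary}[finite-dimensional acting groups]
In the situation of Theorem \ref{thm:measure}, suppose that $Q$ has virtual cohomological dimension $d<\infty$. Then neither $\Gamma_Y$ nor $\Gamma_Y'$ has type $FP_{d+1}$. This applies to every free minimal action of $\Z^d$ on the Cantor set.
\end{corollary}

\begin{proof}
If $Q$ has type $FP_d$, then $H^d(Q;\Z Q)\neq0$ \cite[Section VIII.6]{BrownBook}. Actions of $\Z^d$ have invariant measures, and they have comparison \cite{GL}.
\end{proof}

\begin{example}
For $d=1$, this strengthens Matui's theorem \cite{Matui06} from finite presentability to type $FP_2$. The simple amenable group of \cite{OAI} is $\Gamma_Y'$ for a free minimal action of $\Z^2\times\Z/m$. It is finitely presented, and the corollary shows that it does not have type $FP_3$.
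\end{example}

\subsection{The space of linear orders}\label{sub:orders}

Let $\Omega$ be the set of finite binary strings, and let $H=QV$ act on $\Omega$ as in \cite{FH}. The finitary symmetric group of $\Omega$ is normal in $H$, with quotient $V$ \cite{NS}. The group $H$ has type $F_\infty$ \cite{AAF,FH}.

The pointwise stabilizer $H_\Psi$ of a set $\Psi$ of $r$ strings also has type $F_\infty$. Indeed, after conjugation we may assume that $\Omega-\Psi$ consists of $r+1$ rooted binary trees. Then $H_\Psi$ is the group locally determined by the same partial bijections on this forest. The vertices of its complex in \cite{FH} have type vectors $(a,a+r+1)$, so Proposition 8.10 and the estimate in Example 8.12 of \cite{FH} apply without change.

Let $X$ be the Cantor set of linear orders on $\Omega$. Let $Q=H\times\Z/10$ act on $Y=X\times\Z/10$, and put $\Gamma=\Gamma_Y$.

\begin{theorem}[a measure-preserving group of type $F_\infty$]\label{thm:example}
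The group $\Gamma$ is simple, acyclic, and of type $F_\infty$. It preserves a probability measure on $Y$, and the stabilizer of a random point is a non-atomic invariant random subgroup.
\end{theorem}

\begin{proof}
\emph{The action.}
For finite $\Phi\subseteq\Omega$, partition $Y$ according to the order on $\Phi$ and the second coordinate. The group $\Sym(\Phi)\times\Z/10$ permutes the parts simply transitively. So the action is minimal, the uniform measure is its only invariant probability measure, and comparison holds.

Suppose that $ha\neq a$, and choose $b$ with $b,hb\notin\Phi\cup\{a,ha\}$. Every order on $\Phi$ extends to an order in which $b$ and $hb$ lie between $a$ and $ha$, and $h$ does not preserve such an order. So the action is topologically free. Distinct points have distinct stabilizers in $\Gamma$, which gives the last assertion of the theorem.

\smallskip\noindent\emph{Homology.}
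The module $C(X,\Z)$ is the union of the modules of functions of the order on $\Phi$, and each of these is free of rank one over $\Sym(\Phi)$. So the homology of the finitary symmetric group with coefficients in $C(X,\Z)$ is concentrated in degree zero, where integration identifies it with $\mathbb Q$. Since $V$ is rationally acyclic \cite{Brown92},
\[ H_*(Q;C(Y,\Z))=H_*(H;C(X,\Z))=H_*(V;\mathbb Q) \]
is $\mathbb Q$ in degree zero and vanishes otherwise. The spectrum of Theorem \ref{thm:li} is therefore the Eilenberg--MacLane spectrum of $\mathbb Q$, and $\Gamma$ is acyclic. In particular $\Gamma=\Gamma_Y'$, which is simple by Theorem \ref{thm:nek}.

\smallskip\noindent\emph{The separation condition.}
We check $(S_n)$ for $T=X\times\{0\}$, where $\Lambda(x)=H$. If $Z\not\subseteq T$, the separation set is $H$. Otherwise, let $E$ be the non-empty set of pairs of strings that are ordered differently by $x$ and by some member of $Z$. For the partition by orders on $\Phi$, the separation set is
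\[ \bigcup_{\Psi\in E}A_\Phi(\Psi),\qquad\text{where } A_\Phi(\Psi)=\{h\in H\mid h\Psi\subseteq\Phi\}. \]

For any finite $\Psi$ and large $\Phi$, the set $A_\Phi(\Psi)$ is a non-empty finite union of cosets $hH_\Psi$. So the system $R_K(A_\Phi(\Psi))$ is uniformly $m$-acyclic for every $m$. The same follows for each fixed finite union of such sets, by induction on the number of sets and the Mayer--Vietoris sequence. Here we use that $A_\Phi(\Psi)\cap A_\Phi(\Psi')=A_\Phi(\Psi\cup\Psi')$, and that a simplex of $R_K(H)$ meeting $A_\Phi(\Psi)$ lies in $A_{K\Phi}(\Psi)$.

The group $H$ has finitely many orbits on sets of at most $n$ pairs, so the constants are uniform over those sets. Lemma \ref{lem:unions} gives $(S_n)$.

By Theorem \ref{thm:main}, $\Gamma$ has type $FP_n$ for all $n$. It is finitely presented by Proposition \ref{prop:fp} below, and so it has type $F_\infty$.
\end{proof}

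\subsection{Finite presentability of the example}\label{sub:fp}

We follow the strategy of \cite{OAI}: we build a finitely presented cover, prove that its kernel is central, and then use second homology.

The sets $X\times\{k\}$ are called \emph{sheets}. The group $\Gamma$ contains $H^{10}$, whose $k$th factor $H_k$ acts on sheet $k$. We identify $H$ with the diagonal subgroup. The group $\Gamma$ also contains $B=C(X,\Alt(10))$, which permutes the sheets over each point of $X$.

Let $B_\Phi\subseteq B$ consist of the functions that depend only on the order on $\Phi$. Let $\widehat B$ be the colimit of the finite groups $B_\Phi$ with $\#\Phi\leq6$. Since $\Alt(10)$ is perfect, $B$ and $\widehat B$ are perfect, and both are generated by the $B_\Phi$ with $\#\Phi=2$.

\begin{lemma}[a central extension of $B$]\label{lem:B}
The group $\widehat B\rtimes H$ is finitely presented, and the kernel $Z_0$ of $\widehat B\to B$ is central in $\widehat B$.
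\end{lemma}

\begin{proof}
Fix sets $\Phi_0\subset\dots\subset\Phi_6$ with $\#\Phi_j=j$. The group $H$ is transitive on such chains. So $\widehat B\rtimes H$ is the quotient of $B_{\Phi_6}*H$ by the relations that give the action of the setwise stabilizer of each $\Phi_j$ on $B_{\Phi_j}$. These stabilizers are finitely generated, so finitely many relations suffice.

For distinct $a,b\in\Omega$, consider the functions supported on $\{a<b\}$ in the groups $B_\Phi$ with $a,b\in\Phi$ and $\#\Phi\leq4$. Let $\widehat B_{ab}\subseteq\widehat B$ be the subgroup they generate. Then $\widehat B_{ab}$ and $\widehat B_{ba}$ generate $\widehat B$. They commute, because the union of two such sets $\Phi$ has at most six elements.

Let $\overline B$ be the quotient of $\widehat B$ by its center. It is centerless, as $\widehat B$ is perfect. So it is the direct product of the images of $\widehat B_{ab}$ and $\widehat B_{ba}$. Let $p_{ab}$ be the projection onto the first factor. Any two direct decompositions of a perfect group have a common refinement, given by the commutator subgroups of pairs of factors. Hence the $p_{ab}$ commute.

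The composite $p_{ab}p_{bc}p_{ca}$ kills the constant functions, which normally generate $\overline B$, so it is trivial. Thus, for every finite $\Phi$, the group $\overline B$ is the direct product of the images of the projections $p_o=\prod_{a<_ob}p_{ab}$, where $o$ runs over the linear orders of $\Phi$. The homomorphisms $f\mapsto\prod_op_o(f(o))$ from $B_\Phi$ to $\overline B$ are compatible, and they agree with the canonical maps when $\#\Phi=2$. So $\widehat B\to\overline B$ factors through $B$.
\end{proof}

\begin{proposition}\label{prop:fp}
The group $\Gamma$ is finitely presented.
\end{proposition}

\begin{proof}
\emph{Frames.}
Fix $x\in X$. A \emph{frame} is a triple $\xi=((h_j,i_j))_{j=1,2,3}$ in $Q$ such that the points $(h_jx,i_j)$ are distinct. The group $\Gamma$ acts on frames by composing germs. For each domain $U\subseteq X$ in a sufficiently small neighborhood of $x$, the embeddings $y\mapsto(h_jy,i_j)$ of $U$ define a $3$-cycle $c_\xi(U)$.

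Call $\xi$ \emph{spread} if its three sheets are distinct. In that case $c_\xi(U)$ is conjugate under $H^{10}$ to the function $(i_1\,i_2\,i_3)_U\in B$, which equals $(i_1\,i_2\,i_3)$ on $U$ and $1$ elsewhere. Every frame is carried to a spread frame by an element of $B$. By compactness and Lemma \ref{lem:extend}, $B$ and $H^{10}$ generate $\Gamma$.

\smallskip\noindent\emph{The presentation.}
Amalgamate $\widehat B\rtimes H$ and $H^{10}$ along $H$. For each $k$, add the relations saying that $H_k$ commutes with the functions in $B_{\Phi_2}$ whose values fix $k$. Also add finitely many relations of $\Gamma$ that express the generators as products of conjugates of elements of $\widehat B$. We obtain a perfect, finitely presented group $P$ that maps onto $\Gamma$.

The $H$-conjugates of the functions just mentioned generate a perfect subgroup $\widehat B^k$ of $\widehat B$, which commutes with $H_k$ in $P$. It maps onto the group $B^k\cong C(X,\Alt(9))$ of functions whose values fix $k$. The map $H_2(\Alt(9))\to H_2(\Alt(10))$ is onto, and so is $H_2(B^k)\to H_2(B)$, by the K\"unneth formula. The transgression $H_2(B)\to Z_0$ is onto and natural. It follows that $Z_0\subseteq\widehat B^k$ for all $k$, so the image of $Z_0$ is central in $P$.

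Let $\overline P$ be the quotient of $P$ by this image. It is generated by copies of $B$ and $H^{10}$, in which $H$ acts on $B$ as it does in $\Gamma$, and $H_k$ commutes with $B^k$.

\smallskip\noindent\emph{Lifting $3$-cycles.}
We construct lifts $\hat c_\xi(U)\in\overline P$ of the $c_\xi(U)$ such that
\begin{equation}\label{eq:equiv}
p\,\hat c_\xi(U)\,p^{-1}=\hat c_{p\xi}(U)
\end{equation}
for all $p\in\overline P$. Each such identity is asserted for all $U$ in some neighborhood of $x$, which may depend on $p$ and $\xi$.

For spread $\xi$, put $\hat c_\xi(U)=t(i_1\,i_2\,i_3)_Ut^{-1}$, where $t\in H^{10}$ has coordinate $h_j$ at $i_j$. The other coordinates of $t$ do not matter. So \eqref{eq:equiv} holds for spread $\xi$ and $p\in H^{10}$.

Next let $b\in B$, and let $\xi$ and $b\xi$ both be spread. Suppose first that the values of $b$ fix two sheets of $\xi$, say $i_2$ and $i_3$. For both frames we can take $t=t'h_1$, with $t'\in H_{i_2}H_{i_3}$ and $h_1$ diagonal. Since $b$ commutes with $t'$, equation \eqref{eq:equiv} becomes an identity in $B$, and so it holds.

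For general $b$, composing with constant $3$-cycles of this kind reduces us to the case $b\xi=\xi$. Fix two sheets $l,l'$ not used by $\xi$. The $3$-cycles through $l$ and $l'$ generate any alternating group on a set containing them. So $b$ is a product of functions $(k\,l\,l')_W$ that fix $\xi$, and each of these is covered by the first case.

For an arbitrary frame $\xi$, we can therefore define $\hat c_\xi(U)=b^{-1}\hat c_{b\xi}(U)b$, using any $b\in B$ for which $b\xi$ is spread. Then \eqref{eq:equiv} holds for all $\xi$ and all $p\in B$.

It remains to treat $p\in H_k$. If $\xi$ does not use sheet $k$, choose $b$ in $B^k$; this shows that $p$ fixes both $\xi$ and $\hat c_\xi(U)$. In general, let $p$ be the copy of $h\in H$. Choose a set $J$ of five sheets that contains $k$ and no other sheet used by $\xi$. Let $h_J\in H^{10}$ have coordinate $h$ on $J$ and $1$ elsewhere. We can spread $\xi$ by some $b\in C(X,\Alt(J)\times\Alt(J^c))$. In $\overline P$, the element $h_J$ normalizes this subgroup: it acts as the diagonal $h$ on the first factor and trivially on the second. Thus $h_J=(b')^{-1}h_Jb$ for some $b'\in B$, and \eqref{eq:equiv} holds for $h_J$ and $\xi$. Finally, $h_{J-\{k\}}$ fixes $\xi$ and $\hat c_\xi(U)$. This proves \eqref{eq:equiv}.

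\smallskip\noindent\emph{Conclusion.}
Let $p$ lie in the kernel of $\overline P\to\Gamma$. By \eqref{eq:equiv}, it commutes with every $(i_1\,i_2\,i_3)_U$ with $U$ sufficiently near $x$. Since $x$ was arbitrary and $X$ is compact, $p$ centralizes $B$. As $B$ normally generates $\overline P$, the kernel is central.

So the kernel $N$ of $P\to\Gamma$ satisfies $[[N,P],P]=1$. Since $H_2(\Gamma)=0$ and $H_1(P)=0$, the five-term exact sequence gives $N=[N,P]$. Therefore $N=1$.
\end{proof}

\end{document}
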